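# The rigidity of random regular graphs and of the random graph process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $d\ge 2$ and $k\ge 2d$, a random $k$-regular graph is with high probability rigid, and even globally rigid, in $\mathbb R^d$. This settles a conjecture of Krivelevich, Lew and Michaeli. The degree and the dimension may grow as fast as $n^{1-\gamma}$. In the same range of dimensions, the random graph process becomes rigid at the first moment when it has minimum degree at least $d$ and at least $dn-\binom{d+1}2$ edges. We also prove a conjecture of Király, Theran and Tomioka on low-rank matrix completion from a random regular set of entries. The proofs count stresses over a finite field, adapting the method by which Mészáros proved that random regular graphs have invertible adjacency matrices.

## 1. Introduction

We work with three random graphs on $n$ vertices. For $kn$ even, $G_{n,k}$ is a uniform random simple $k$-regular graph. For $n$ even, $B_{n,k}$ is a uniform random simple $k$-regular bipartite graph with two sides of size $n/2$. The *random graph process* $G(n,0),G(n,1),\dots$ adds the edges of the complete graph in a uniform random order. We write *whp* for "with probability tending to $1$ as $n\to\infty$". A constant $\gamma>0$ is fixed throughout.

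Place each vertex $u$ of a graph at a point $p_u\in\mathbb R^d$. The placement is *generic* if its coordinates are algebraically independent. The graph is *globally $d$-rigid* if, for generic $p$, every placement with the same edge lengths is congruent to $p$. It is *$d$-rigid* if this holds for all placements close enough to $p$. A $d$-rigid graph on $n>d$ vertices has minimum degree at least $d$, and its number of edges is at least
$$m_d=dn-\binom{d+1}2 .$$

Our first two theorems show that, for these random graphs, the trivial conditions suffice.

**Theorem 1.1.** *Let $d=d(n)\ge2$ and $k=k(n)$ satisfy $2d\le k\le n^{1-\gamma}$. Then whp $G_{n,k}$ is globally $d$-rigid, and in particular $d$-rigid.*

If $k<2d$ and $n>d(d+1)$, then a $k$-regular graph has fewer than $m_d$ edges. So the bound $2d$ is optimal in this range, which includes every fixed $d$.

**Theorem 1.2.** *Let $1\le d=d(n)\le n^{1-\gamma}$, and let $\tau_d$ be the first time at which the random graph process has minimum degree $d$. Then whp the first time at which the process is $d$-rigid equals $\max(\tau_d,m_d)$.*

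A bipartite graph describes a set of entries of a matrix, its two sides being the rows and the columns. Call it *uniquely completable in rank $d$* if, for generic $p$, the matrix $(\langle p_u,p_w\rangle)$ is the only complex matrix of rank at most $d$ with its values at these entries.

**Theorem 1.3.** *For fixed $d\ge2$ and $k\ge 2d$, whp $B_{n,k}$ is uniquely completable in rank $d$.*

For $k=2d$, the number of known entries exceeds the dimension $dn-d^2$ of the space of rank $d$ matrices by only $d^2$.

All three theorems come from a statement about linear dependencies. Let $\theta\in\{0,1\}$, and let $p$ be a placement of a graph $H$ in $K^d$, where $K$ is a field. A *stress* is a function $\omega:E(H)\to K$ such that
$$\sum_{w:\,uw\in E(H)}\omega_{uw}\,(p_w-\theta p_u)=0\qquad\text{for every vertex }u. \tag{1.1}$$
We call $H$ *independent* if a generic real placement has no nonzero stress, and *dependent* otherwise. This defines the *rigidity matroid* $\mathcal R_d$ for $\theta=1$, and the *completion matroid* $\mathcal C_d$ for $\theta=0$.

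Write $v(F)$ and $e(F)$ for the numbers of vertices and edges of a graph $F$. For $C\geq 1$, a random graph $G$ on $n$ vertices is *$(C,d)$-spread* if
$$\mathbb P(F\subset G)\le (Cd/n)^{e(F)}$$
for every fixed graph $F$ on its vertex set.

**Theorem 1.4.** *Fix $C\ge1$ and $0<\varepsilon<1$. Let $2\le d=d(n)\le n^{1-\gamma}$, and let $G$ be $(C,d)$-spread. Then whp the following holds in both $\mathcal R_d$ and $\mathcal C_d$: every dependent subgraph of $G$ contains a subgraph $F$ with $e(F)>(1-\varepsilon)d\,v(F)$.*

Nothing like this holds for arbitrary graphs. For example, $K_{d+2}$ is dependent in $\mathcal R_d$ with only $(d+1)/2$ edges per vertex.

The idea of the proof comes from Mészáros [15]; see also Huang [8]. To prove that the adjacency matrix of a random regular graph is invertible over $\mathbb R$, one reduces it modulo a prime and estimates the expected number of kernel vectors. These vectors are sorted by the empirical distribution of their local values, and the randomness of the matchings compensates for the number of vectors of each type. In our setting the matrix also depends on the placement, so we count placements and stresses together. This allows us to solve (1.1) for the position of one neighbor of $u$, which gives the right bound for all types at once.

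We now compare these results with earlier work. Jackson, Servatius and Servatius [9] proved Theorem 1.1 for $d=2$ and fixed $k$. Their proof uses combinatorial descriptions of rigidity in the plane. Krivelevich, Lew and Michaeli [12] showed that, for fixed $k$, the graph $G_{n,k}$ is whp $d$-rigid when $k$ is a large multiple of $d\log d$. They conjectured that $k\ge2d$ suffices, and later removed the logarithm [13]. Peled [17] determined the asymptotic rank of sparse random graphs in $\mathcal R_d$. For $G_{n,k}$ with fixed $k$, this gives $\min(k/2,d)n+o(n)$, whereas rigidity requires the rank to be exactly $m_d$.

For fixed $d$, Theorem 1.2 is due to Lew, Nevo, Peled and Raz [14]. Peled and Peleg [18] studied the largest dimension in which the binomial random graph with edge probability $\varrho$ is rigid. Below an explicit constant multiple of $\log n/n$, it equals the minimum degree. From there up to $\varrho=o(n^{-1/2})$, they showed that it is $(1/2+o(1))n\varrho$, as conjectured in [12]. Theorem 1.2 extends this to $\varrho\le n^{-\gamma}$, and replaces the asymptotic threshold by the exact number of edges. Our method does not reach dimensions $d=n^{1-o(1)}$.

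Király, Theran and Tomioka [11] conjectured that $B_{n,2d}$ whp leaves only finitely many rank $d$ completions. Theorem 1.3 is stronger than this.

There is also a consequence for Gaussian graphical models. The maximum likelihood threshold of a graph is at most $d+1$ if the graph is independent in $\mathcal R_d$ [6]. It is at least $d+2$ if the graph is globally $d$-rigid and has at least $d+2$ vertices [2]. By Theorems 1.1 and 1.4, for fixed $k\ge4$ this threshold whp equals $\lfloor k/2\rfloor+2$ for $G_{n,k}$.

**The structure of the paper**

Section 2 collects standard facts and states a quantitative form of Theorem 1.4 for fixed $d$. We prove it in Section 3, and pass to growing dimension in Section 4. Theorems 1.1 and 1.2 are deduced in Section 5. Section 6 explains the changes needed for Theorem 1.3. Three routine estimates on random graphs are postponed to Section 7.

## 2. Preliminaries

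By passing to subsequences, we may always assume that each of $d$ and $k$ is constant or tends to infinity. We also assume that $n$ is large.

The *rank* of a graph is the largest size of an independent set of its edges. A *circuit* is a minimal dependent graph. The *closure* of a graph consists of all pairs of vertices whose addition does not increase the rank. We use the following standard facts.

1. If some placement of $H$ over $\mathbb R$ or a finite field has no nonzero stress, then $H$ is independent. Indeed, some maximal minor of the system (1.1) is then a nonzero integer polynomial in $p$. In particular, independence is preserved when $d$ increases.
2. A graph on $n>d$ vertices has rank at most $m_d$ in $\mathcal R_d$, with equality exactly when it is $d$-rigid [1]. A $d$-rigid graph is rigid in every smaller dimension, by coning [21].
3. A bipartite graph on $n$ vertices, with at least $d$ on each side, has rank at most $dn-d^2$ in $\mathcal C_d$. Equality holds exactly when a generic rank $d$ matrix has finitely many completions [11]. We then call the graph *completable*.
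4. Adding a new vertex with at least $d$ neighbors preserves $d$-rigidity and completability. Adding one with at least $d+1$ neighbors preserves global $d$-rigidity.

For fixed $k\ge3$ and even $n$, both $G_{n,k}$ and $B_{n,k}$ are contiguous to the corresponding union of $k$ random disjoint perfect matchings [10, 16]. Thus an increasing property that holds whp for degree $k$ also holds whp for every larger fixed degree.

The next two lemmas are proved in Section 7.

**Lemma 2.1.** *For every $C\ge1$ there is a $\delta=\delta(C)>0$ with the following property. If $d\ge2$ and $G$ is $(C,d)$-spread, then with probability $1-O_C(n^{-d/40})$, every nonempty set of $s\le\delta n$ vertices spans fewer than $(1+d/20)s$ edges.*

It will matter that $\delta$ does not depend on $d$.

**Lemma 2.2.** *Let $G=G_{n,k}$ with $3\le k\le n^{1-\gamma}$, or let $G=B_{n,k}$ with fixed $k\ge3$. Then $G$ is $(8,k)$-spread. Moreover, there is a constant $c>0$ such that whp every vertex set $U$ is joined to its complement by at least $ck\min(|U|,n-|U|)$ edges.*

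The main step towards Theorem 1.4 is its version in fixed dimension.

**Theorem 2.3.** *Fix $d\ge2$, $C\ge1$ and $\eta>0$, and let $G$ be $(C,d)$-spread. With probability $1-O_{C,d,\eta}(n^{-d/40})$, the maximum degree of $G$ is at most $\log^2n$, and every subgraph of $G$ that is dependent in $\mathcal R_d$ or $\mathcal C_d$ contains a subgraph $F$ with*
$$v(F)\ge\delta(C)n\qquad\text{and}\qquad e(F)\ge d\,v(F)-\eta n .$$

## 3. Counting stresses over a finite field

In this section $d,C,\eta$ and $\theta$ are fixed, and implicit constants may depend on them. Choose a prime $q$ between $\log^{5d}n$ and $2\log^{5d}n$, and put $V=\mathbb F_q^d$. We call the elements of $V$ *colors*, and a placement in $V$ a *coloring*.

### 3.1. The number of stressed graphs

A *stressed graph* on a set $S$ is a triple $(F,a,\omega)$. Here $F$ is a graph on $S$ with minimum degree at least $2$, $a\in V^S$ is a coloring, and $\omega$ is a nowhere zero stress for this coloring. It is *$B$-balanced* if, for each color, the degrees of the vertices of that color sum to at most $B$.

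**Lemma 3.1.** *The number of $B$-balanced stressed graphs with $t$ edges on a given set of $s$ vertices is at most*
$$4^{s+t}\,(t+1)^{q|V|^2}\,(qB|V|)^t .$$

*Proof.* Every component of $F$ contains a cycle, so $F$ has an orientation in which all out-degrees are positive. Fix such an orientation for each $F$. There are at most $4^{s+t}$ possibilities for the in-degrees $i(u)$ and the out-degrees $o(u)\ge1$.

Give an edge directed from $u$ to $w$ the label $(a_u,a_w,\omega_{uw})\in V\times V\times\mathbb F_q^*$. Let $m(\lambda)$ be the number of edges with label $\lambda$, and call the function $m$ the *type*. There are at most $(t+1)^{q|V|^2}$ types. Those that occur satisfy
$$\sum_{b\in V}\ \sum_{\omega\in\mathbb F_q^*}m(b,z,\omega)\le B\qquad\text{for every }z\in V. \tag{3.1}$$
Fix the degrees and the type. It remains to bound the number of stressed graphs by $(qB|V|)^t$.

Attach $i(u)$ incoming and $o(u)$ outgoing half-edges to each vertex $u$. A *pattern at $u$* consists of a color $z$, and a pair $(b_h,\omega_h)\in V\times\mathbb F_q^*$ for each half-edge $h$ at $u$, such that
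$$\sum_h\omega_h(b_h-\theta z)=0. \tag{3.2}$$
It gives an outgoing half-edge the label $(z,b_h,\omega_h)$, and an incoming half-edge the label $(b_h,z,\omega_h)$.

Every stressed graph under consideration can be built in two steps. First choose a pattern at each vertex, so that each label $\lambda$ appears on $m(\lambda)$ incoming and $m(\lambda)$ outgoing half-edges. Then match the outgoing half-edges to the incoming ones, preserving labels. The number of choices in the second step is
$$\prod_\lambda m(\lambda)!\le\prod_\lambda m(\lambda)^{m(\lambda)}=\prod_{h\text{ incoming}}m(\text{label of }h).$$

Define the weight of a pattern to be the product of $m(b_h,z,\omega_h)$ over its incoming half-edges. Let $Z_u$ be the total weight of the patterns at $u$. Dropping the condition on the frequencies of the labels, we see that our count is at most $\prod_uZ_u$.

To bound $Z_u$, first choose $z$, in $|V|$ ways. By (3.1), summing over the incoming half-edges contributes at most $B^{i(u)}$. For each outgoing half-edge but the last, there are at most $q|V|$ choices. For the last one, we choose $\omega_h\ne0$, and then (3.2) determines $b_h$. Hence
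$$Z_u\le |V|\cdot B^{i(u)}\cdot(q|V|)^{o(u)-1}\cdot q=B^{i(u)}(q|V|)^{o(u)} .$$
Both the in-degrees and the out-degrees sum to $t$, so $\prod_uZ_u\le(qB|V|)^t$. ∎

### 3.2. Many colorings are nondegenerate

Call a graph on $n$ vertices *tame* if it has at most $3Cdn$ edges and maximum degree at most $\log^2n$. Put
$$B=25Cdn/|V| .$$
A coloring $a$ of a graph is *nondegenerate* if it has two properties:

(i) For every vertex $u$, any $d$ or fewer of the vectors $a_w-\theta a_u$, with $w$ adjacent to $u$, are linearly independent.

(ii) For each color, the degrees of the vertices of that color sum to at most $B$.

**Lemma 3.2.** *A tame graph has at least $(|V|/2)^n$ nondegenerate colorings.*

*Proof.* Color the vertices one at a time. When coloring $u$, consider the at most $\log^4n$ already colored vertices within distance two of $u$. If $\theta=1$, forbid the affine hull of the colors of any $d$ or fewer of them. If $\theta=0$, forbid the linear span of the colors of any $d-1$ or fewer of them. This excludes $O(\log^{4d}n)$ proper affine subspaces, and hence $o(|V|)$ colors. It guarantees (i).

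Also forbid every color whose current degree sum is at least $24Cdn/|V|$. All degrees together sum to at most $6Cdn$, so at most $|V|/4$ colors are forbidden in this way. As $\log^2n\le Cdn/|V|$, this guarantees (ii). At least $|V|/2$ colors remain available at every step. ∎

### 3.3. The proof of Theorem 2.3

The spread condition gives
$$\mathbb P(\deg u\ge j)\le\frac{(Cd)^j}{j!}\qquad\text{and}\qquad\mathbb P(e(G)\ge j)\le\Big(\frac{3Cdn}{2j}\Big)^j .$$
So the probability that $G$ is not tame decays faster than any power of $n$.

Say that $G$ is *bad* if it is tame and has a dependent subgraph $H$ with the following property: every nonempty subgraph $F\subset H$ of minimum degree at least $d+1$ satisfies
$$e(F)<d\,v(F)-\eta n. \tag{3.3}$$
A graph of minimum degree at least $d+1$ has at least $1+d/20$ edges per vertex. By Lemma 2.1, it is therefore enough to show that $G$ is bad with probability at most $\exp(-n)$.

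Let $X$ count the triples $(F,a,\omega)$ in which $F\subset G$ satisfies (3.3), $a\in V^n$, and $(F,a|_{V(F)},\omega)$ is a $B$-balanced stressed graph.

Suppose that $G$ is bad, and take any nondegenerate coloring $a$ of $G$. Since $H$ is dependent, it has a nonzero stress for $a$. By (i), the support of this stress is a graph $F$ of minimum degree at least $d+1$, which therefore satisfies (3.3). By (ii), we obtain a triple counted by $X$. Lemma 3.2 now gives $X\ge(|V|/2)^n$.

On the other hand, Lemma 3.1 and the spread condition give
$$\mathbb EX\le\sum_{s\le n}\ \sum_{t<ds-\eta n}\binom ns|V|^{n-s}\Big(\frac{Cd}n\Big)^t4^{s+t}(t+1)^{q|V|^2}(25Cd\,qn)^t .$$
The powers of $n$ cancel, and $q|V|^2$ is bounded by a power of $\log n$. Also $q^t|V|^{-s}=q^{t-ds}\le q^{-\eta n}$. Thus
$$\mathbb EX\le|V|^n\exp(O(n))\,q^{-\eta n}.$$
By Markov's inequality, $G$ is bad with probability at most $\exp(O(n))q^{-\eta n}$. Since $q\to\infty$, this is at most $\exp(-n)$. ∎

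## 4. Passing to growing dimension

### 4.1. Splitting the coordinates

For disjoint vertex sets, let $H[V_i,V_j]$ be the bipartite graph of the edges of $H$ between them. For $\mathcal R_d$, the next lemma is a form of the splitting theorem of Gross and Sullivant [6]. Its case $r=1$ is closely related to the rigid partitions of [12]. In dimension zero, only edgeless graphs are independent.

**Lemma 4.1.** *Let $V_1,\dots,V_L$ partition the vertices of $H$, and suppose that $H[V_i,V_j]$ is independent in $\mathcal C_r$ whenever $i\ne j$.*

*(a) If $Lr\le d+1$ and each $H[V_i]$ is independent in $\mathcal R_{r-1}$, then $H$ is independent in $\mathcal R_d$.*

*(b) If $Lr\le d$ and each $H[V_i]$ is independent in $\mathcal C_r$, then $H$ is independent in $\mathcal C_d$.*

*Proof.* We may assume that $Lr=d+\theta$. Split $\mathbb R^{Lr}$ into coordinate subspaces $E_1,\dots,E_L$ of dimension $r$. In case (a), identify $\mathbb R^d$ with the affine hyperplane on which the coordinates sum to $1$. Place $V_i$ generically in $E_i$, subject in case (a) to lying on this hyperplane.

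Let $\omega$ be a stress, and let $u\in V_i$. Projecting (1.1) to $E_i$ shows that $\omega$ restricts to a stress of $H[V_i]$. So it vanishes there. Projecting to $E_j$ with $j\ne i$ gives
$$\sum_{w\in V_j}\omega_{uw}p_w=0 .$$
Thus $\omega$ restricts to a stress of $H[V_i,V_j]$ with $\theta=0$, in dimension $r$.

The normalization in case (a) is harmless here. Replacing each $p_u$ by $c_up_u$, with $c_u\neq0$, replaces such a stress by $\omega_{uw}/(c_uc_w)$, and generic scalars $c_u$ make the placement generic. Hence these restrictions vanish too, and $\omega=0$. ∎

### 4.2. The proof of Theorem 1.4

If $d$ is constant, apply Theorem 2.3 with $\eta=\varepsilon\delta(C)$. Assume from now on that $d\to\infty$.

Put $\delta=\delta(4C)$. Fix an integer $r\ge2$ so large that, with $\beta=(1-\varepsilon/2)r$,
$$r\ge120/\gamma,\qquad(1-\varepsilon)(r+1)<\beta,\qquad\varepsilon r\delta/2>\sqrt r+2. \tag{4.1}$$
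Let $L=\lfloor d/(r+1)\rfloor$. We consider partitions $V_1,\dots,V_L$ of the vertex set with prescribed class sizes that differ by at most one.

The *blocks* of $G$ are $G_{ii}=G[V_i]$ and $G_{ij}=G[V_i,V_j]$ for $i<j$. The number $n_{ij}$ of vertices of a block satisfies
$$n^\gamma\le n_{ij}\le4rn/d .$$
So for a fixed partition, each block is $(4C,r)$-spread.

Call a partition *suitable* if every block satisfies the conclusion of Theorem 2.3 in dimension $r$, with $\eta=1$. By (4.1), a given block fails with probability $O(n^{-3})$. Hence a given partition is suitable with probability $1-O(1/n)$. By Markov's inequality, whp at least half of all partitions are suitable for $G$. Fix such a $G$.

Let $H\subset G$ be such that all its subgraphs satisfy $e(F)\le(1-\varepsilon)d\,v(F)$. We must show that $H$ is independent. By Hakimi's theorem [7], $H$ has an orientation with all out-degrees at most $\lceil(1-\varepsilon)d\rceil$. Choose the partition uniformly at random, and define
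$$Y_{ij}=\max_F\big(e(F)-\beta v(F)\big),$$
where $F$ ranges over the subgraphs of $H\cap G_{ij}$ of maximum degree at most $\log^2n$, including the empty one.

Given the class of a vertex $u$ of this block, its out-degree $D_u$ in $H\cap G_{ij}$ is hypergeometric. Its mean is at most $(1-\varepsilon+o(1))(r+1)\le\beta$, and its variance is at most its mean. Therefore $\mathbb E(D_u-\beta)_+\le\sqrt r$. Since $Y_{ij}\le\sum_u(D_u-\beta)_+$, we get
$$\mathbb EY_{ij}\le\sqrt r\,n_{ij}.$$

Reveal the $n_{ij}$ vertices of the block one at a time. Deleting a vertex from the block changes $Y_{ij}$ by at most $\log^2n$, so transposing two vertices changes it by at most $2\log^2n$. Azuma's inequality gives
$$\mathbb P\big(Y_{ij}>(\sqrt r+1)n_{ij}\big)\le\exp\Big(-\frac{n^\gamma}{8\log^4n}\Big).$$
Consequently, some suitable partition has $Y_{ij}\le(\sqrt r+1)n_{ij}$ for all $i\le j$.

If some $H\cap G_{ij}$ were dependent in $\mathcal R_r$ or $\mathcal C_r$, suitability would give
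$$Y_{ij}\ge(r-\beta)\delta n_{ij}-n_{ij}>(\sqrt r+1)n_{ij},$$
by (4.1). So all these graphs are independent in both matroids. Lemma 4.1, with $r+1$ in place of $r$, shows that $H$ is independent in $\mathcal R_d$ and in $\mathcal C_d$. ∎

## 5. From large circuits to rigidity

For graphs with about $dn$ edges, Theorem 1.4 will imply that every circuit uses almost all the edges. We will deduce that the closure is almost complete. The plan of passing from a dense closure to rigidity is that of [14].

**Lemma 5.1.** *Let $d\le n^{1-\gamma}$. Suppose that $H$ has $n-O(1)$ vertices, and that its closure in $\mathcal R_d$ misses only $o(n^2)$ pairs. If $H$ is not $d$-rigid, then there is a nonempty set $W$ of $o(n)$ vertices, each of which has fewer than $d$ neighbors outside $W$.*

*Proof.* Let $\bar H$ be the closure. There is a set $U_0$ of $n-o(n)$ vertices, each with $o(n)$ non-neighbors in $\bar H$. Partition $U_0$ at random into $d+1$ classes of almost equal size. Each class has at least $n^\gamma/3$ vertices. By Hoeffding's inequality, there is a partition in which every vertex is adjacent in $\bar H$ to more than half of each other class.

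Every $\bar H[V_i,V_j]$ is then connected. Choose a spanning tree in each. Forests are independent in $\mathcal C_1$, so the union of these trees is independent in $\mathcal R_d$ by Lemma 4.1. Its number of edges is
$$\sum_{i<j}(|V_i|+|V_j|-1)=d|U_0|-\binom{d+1}2 .$$
Thus $\bar H[U_0]$ is $d$-rigid.

Take a maximal $U\supset U_0$ for which $\bar H[U]$ is $d$-rigid, and let $W$ be its complement. Since $H$ and $\bar H$ have the same rank, $W$ is nonempty. By maximality, no vertex of $W$ has $d$ neighbors in $U$. ∎

### 5.1. The proof of Theorem 1.1

In the next two lemmas, $G=G_{n,k}$, where $2d\le k\le n^{1-\gamma}$ and $k/d\to2$. By Lemma 2.2, $G$ is $(24,d)$-spread.

**Lemma 5.2.** *If $d\ge2$, then whp every dependent subgraph of $G$ contains a $1-o(1)$ fraction of the edges of $G$.*

*Proof.* Let $c$ be as in Lemma 2.2, and fix $0<\varepsilon<c/2$. By Theorem 1.4, whp every dependent subgraph contains a graph $F$, on a vertex set $U$, with $e(F)>(1-\varepsilon)d|U|$. The number of edges of $G$ leaving $U$ is at most
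$$k|U|-2e(F)\le2\varepsilon k|U| .$$
Lemma 2.2 forces first $|U|>n/2$, and then $n-|U|\le2\varepsilon n/c$. So $e(F)\ge(1-\varepsilon)(1-2\varepsilon/c)dn$. Since $\varepsilon$ is arbitrary and $e(G)=(1+o(1))dn$, the lemma follows. ∎

**Lemma 5.3.** *If $d\ge3$ and $v$ is a fixed vertex, then whp $G-v$ is $d$-rigid.*

*Proof.* Let $\rho(G)$ be the rank of $G-v$. Choose two independent uniform oriented edges $(u,x)$ and $(w,y)$ of $G$. Call the choice *valid* if the four vertices are distinct and neither $uw$ nor $xy$ is an edge. For a valid choice, put
$$G'=G-ux-wy+uw+xy,$$
and otherwise put $G'=G$.

The map $(G,u,x,w,y)\mapsto(G',u,w,x,y)$ is an involution on the valid tuples. So $(G,G')$ and $(G',G)$ have the same distribution, and
$$\mathbb P\big(\rho(G')>\rho(G)\big)=\mathbb P\big(\rho(G')<\rho(G)\big). \tag{5.1}$$
The choice is valid and avoids $v$ with probability $1-O(k/n)$.

The number of edges of $G-v$ exceeds its rank by at least
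$$d(n-2)-\Big(d(n-1)-\binom{d+1}2\Big)=\binom d2\ge2. \tag{5.2}$$
Thus $G-v$ contains a circuit, and by Lemma 5.2 this circuit whp contains $ux$. By (5.2), the graph $G-v-ux$ still contains a circuit, which whp contains the independently chosen edge $wy$. So whp deleting both edges leaves the rank and the closure of $G-v$ unchanged.

It follows that the right side of (5.1) is $o(1)$. On the same event, $\rho(G')>\rho(G)$ whenever $uw$ is outside the closure of $G-v$. By (5.1), $uw$ therefore lies in this closure whp. Given $G$, the vertices $u$ and $w$ are independent and uniform. Hence whp the closure misses only $o(n^2)$ pairs.

Suppose that $G-v$ is not rigid, and take $W$ from Lemma 5.1. Each vertex of $W$ has at least $k-d+1\ge d+1$ neighbors in $W\cup\{v\}$. In particular, $|W|\ge d+1$. The number of edges spanned by $W\cup\{v\}$ is at least
$$\frac{d+1}2|W|\ge\frac{(d+1)^2}{2(d+2)}(|W|+1)\ge\Big(1+\frac d{20}\Big)(|W|+1).$$
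By Lemma 2.1, whp no such set exists. ∎

For global rigidity we use a lemma of Tanigawa [19]. Let $H^v$ be obtained from $H$ by joining all pairs of neighbors of $v$. The lemma states that if $\deg v\ge d+1$, the graph $H-v$ is $d$-rigid, and $H^v-v$ is globally $d$-rigid, then $H$ is globally $d$-rigid.

The last hypothesis holds whenever $H^v$ is globally $d$-rigid. Indeed, a second placement of $H^v-v$ with the same edge lengths places the neighbors of $v$ congruently, so it extends to $v$.

*Proof of Theorem 1.1.* The cases $k=4,5$ are in [9]. By contiguity, we may assume that $k\ge6$ is even if it is constant. Put $D=\lfloor k/2\rfloor$. Then $D\ge\max(d,3)$ and $k/D\to2$.

Call a vertex $v$ *removable* if $G-v$ is $d$-rigid. By Lemma 5.3 in dimension $D$ and Markov's inequality, whp all but $o(n)$ vertices are removable. Only $o(kn)$ edges meet the other vertices. So by Lemma 2.2, the removable vertices induce a graph with a component $S$ of size $n-o(n)$.

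Starting with $H=G$, replace $H$ by $H^v$ as long as some removable vertex $v$ has two non-adjacent neighbors in $H$. At every step, $H-v\supset G-v$ is rigid. By Tanigawa's lemma, it is enough to show that the final graph $H$ is globally rigid.

In this graph, adjacent removable vertices have the same closed neighborhood. Hence $S$ is a clique. Enlarge $S$ by repeatedly adding a vertex with at least $d+1$ neighbors in the current set. This preserves global rigidity.

Suppose that a nonempty set $W$ is left over. Then $|W|=o(n)$, and $G[W]$ has minimum degree at least $k-d\ge D$. As $D/2\ge1+D/20$, Lemma 2.1 excludes this whp. ∎

### 5.2. The proof of Theorem 1.2

For constant $d$, the theorem is the main result of [14]. Assume that $d\to\infty$, and put $\tau=\max(\tau_d,m_d)$. The process is not $d$-rigid before time $\tau$. We need one more estimate, proved in Section 7.

**Lemma 5.4.** *There is a constant $\alpha>0$ such that whp, in $G(n,\tau)$, every nonempty set $W$ of at most $\alpha n$ vertices contains a vertex with at least $d$ neighbors outside $W$.*

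Consider $G=G(n,m_d+1)$. This graph is $(3,d)$-spread, and it is always dependent. By Hoeffding's inequality and a union bound, whp every vertex set $U$ spans at most
$$d|U|^2/n+d^{3/4}n \tag{5.3}$$
edges.

Fix a small $\varepsilon>0$. By Theorem 1.4, whp every circuit of $G$ contains a subgraph $F$ with $e(F)>(1-\varepsilon)d\,v(F)$. Lemma 2.1 gives $v(F)\ge\delta(3)n$, and then (5.3) gives $v(F)\ge(1-\varepsilon-o(1))n$. As $\varepsilon$ is arbitrary, whp all but an $o(1)$ fraction of the edges of $G$ lie in a circuit.

Given $G$, the edge added last is uniform among its edges. So whp it lies in the closure of $G(n,m_d)$. Given $G(n,m_d)$, however, the same edge is a uniform non-edge. Therefore whp the closure of $G(n,m_d)$ misses only $o(n^2)$ pairs.

The closure of $G(n,\tau)$ contains this closure. Lemmas 5.1 and 5.4 now show that whp $G(n,\tau)$ is $d$-rigid. ∎

## 6. Matrix completion: changes to the proofs

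By contiguity, it is enough to prove Theorem 1.3 for $G=B_{n,2d}$. We work in $\mathcal C_d$, and take closures inside the complete bipartite graph.

**Lemma 6.1** (The analogue of Lemma 5.3). *For a fixed vertex $v$, whp $G-v$ is completable.*

*Proof.* In the proof of Lemma 5.1, partition the rows of $U_0$ into $d$ classes, and the columns into $d$ classes. Choose a spanning tree between each row class and each column class. Let $V_i$ be the union of the $i$th row class and the $i$th column class. Lemma 4.1(b), with $r=1$, shows that the resulting $d|U_0|-d^2$ edges are independent. Thus Lemma 5.1 holds with "completable" in place of "$d$-rigid".

The proof of Lemma 5.2 is unchanged. In the proof of Lemma 5.3, orient the two edges so that $u$ is a row and $w$ is a column. The bound (5.2) becomes $d^2-d\ge2$, which holds for every $d\ge2$. The rest of that proof applies as written. ∎

Uniqueness will follow from a bilinear version of Tanigawa's argument. The form $\langle\cdot,\cdot\rangle$ is extended bilinearly to $\mathbb C^d$.

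**Lemma 6.2.** *Let $H$ be a bipartite graph with more than $d$ vertices on each side, and let $v$ be a vertex of degree at least $d$ such that $H-v$ is completable. Let $p$ be generic, and let $p'$ be a complex placement with $\langle p'_u,p'_w\rangle=\langle p_u,p_w\rangle$ on every edge. Then there is a unique $A_v\in GL_d(\mathbb C)$ with $p'_w=A_vp_w$ for all neighbors $w$ of $v$.*

*Proof.* Say $v$ is a row. Let $K$ be the algebraic closure of the field generated by the coordinates of the $p_u$ with $u\ne v$. Let $M'$ be the matrix $(\langle p'_u,p'_w\rangle)$ with row $v$ deleted.

The matrix $M'$ is one of finitely many completions of data from $K$, so its entries lie in $K$. It has rank exactly $d$. Indeed, its prescribed entries generate a field whose transcendence degree is the dimension of the variety of rank $d$ matrices.

The linear relations among the column vectors $p'_w$ are therefore the same as those among the columns of $M'$. In particular, the relations supported on the neighbors of $v$ are spanned by relations with coefficients in $K$.

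Let $\sum_wc_wp'_w=0$ be such a relation. Pairing it with $p'_v$ gives
$$\Big\langle p_v,\sum_wc_wp_w\Big\rangle=0 .$$
The coordinates of $p_v$ are linearly independent over $K$, so $\sum_wc_wp_w=0$. Hence some linear map sends $p'_w$ to $p_w$ for every neighbor $w$ of $v$. These $p_w$ span $\mathbb C^d$, so the map is invertible and unique. Its inverse is $A_v$. ∎

*Proof of Theorem 1.3.* Call $v$ removable if $G-v$ is completable. As in Section 5.1, whp there is a connected set $S$ of $n-o(n)$ removable vertices. Let $p$ be generic, and write any completion of rank at most $d$ as $(\langle p'_u,p'_w\rangle)$.

Take adjacent vertices $v,u\in S$, with $v$ a row. Add $d$ new rows with the same neighbors as $v$. In $p$, give them new generic vectors $x_1,\dots,x_d$. In $p'$, give them the vectors $A_v^{-T}x_i$. The two placements still give the same values on all edges.

The enlarged graph remains completable after deleting $u$, because each new row keeps $2d-1\ge d$ neighbors. Apply Lemma 6.2 to $u$ in this graph. The old neighbors of $u$ show that the resulting matrix is $A_u$, and the new ones show that it is $A_v^{-T}$. So $A_u=A_v^{-T}$.

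Since $S$ is connected, there is a single matrix $A$ such that $p'=Ap$ on the columns in $S$, and $p'=A^{-T}p$ on the rows in $S$. By changing the factorization of the completion, we may assume that $A$ is the identity.

If $p'=p$ at $d$ neighbors of a vertex, then $p'=p$ at that vertex. So the set on which $p'\ne p$ has size $o(n)$ and induces a graph of minimum degree at least $d+1$. By Lemma 2.1, whp every such set is empty. ∎

## 7. Estimates for unlikely events

*Proof of Lemma 2.1.* Put $x=s/n\le\delta$ and $t=\lceil(1+d/20)s\rceil$. If $30C\delta\le1$, then the expected number of pairs consisting of a set of $s$ vertices and $t$ edges inside it is at most
$$\Big(\frac3x\Big)^s\Big(\frac{3s^2Cd}{2tn}\Big)^t\le\Big(\frac3x(30Cx)^{1+d/20}\Big)^s=\big(90C(30Cx)^{d/20}\big)^s .$$
If $\delta$ is small in terms of $C$, this is at most $x^{ds/40}$ for all $d\ge2$. Since $(s/n)^s\le(2\delta)^{s-1}/n$, the sum over $s\le\delta n$ is $O_C(n^{-d/40})$. ∎

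*Proof of Lemma 2.2.* The expansion statement for $G_{n,k}$ with fixed $k$ is due to Bollobás [3]. For $k\to\infty$, it follows from the bound $O(\sqrt k)$ on the second eigenvalue [5, 20]. For $B_{n,k}$, it follows from the bound $2\sqrt{k-1}+o(1)$ on the second eigenvalue [4].

For the spread condition we use the standard switching argument. Put $h=kn/2-2k^2$. Let $F$ have fewer than $h$ edges, and let $uw\notin F$. Suppose that $G$ contains $F$ and $uw$.

Choose an oriented edge $(x,y)$ of $G$ outside $F$, such that $x$ is neither equal nor adjacent to $u$, and $y$ is neither equal nor adjacent to $w$. In the bipartite case, $x$ is taken on the side of $w$. There are at least $h-e(F)$ choices. Replacing $uw,xy$ by $ux,wy$ gives a regular graph containing $F$, and each graph arises in at most $k^2$ ways. Hence
$$\mathbb P(uw\in G\mid F\subset G)\le\frac{k^2}{h-e(F)} .$$

So a graph with $t\le h$ edges is contained in $G$ with probability at most
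$$\frac{k^{2t}}{h(h-1)\cdots(h-t+1)}\le\Big(\frac{\mathrm e k^2}{h}\Big)^t\le\Big(\frac{6k}n\Big)^t .$$
For $h<t\le kn/2$, apply this to $h$ of the edges. The loss is a factor of at most $(n/k)^{2k^2}=\exp(o(t))$, so the probability is at most $(8k/n)^t$. ∎

*Proof of Lemma 5.4.* Generate the process from independent uniform labels in $[0,1]$ on the pairs. Let $\Gamma(\varrho)$ consist of the pairs with label at most $\varrho$.

First suppose that $d\ge100\log n$. Whp $\Gamma(1.9d/n)\subset G(n,\tau)$. Let $|W|=s\le n/20$. In $\Gamma(1.9d/n)$, the vertices of $W$ have independent numbers of neighbors outside $W$. By Chernoff's bound, each of these is less than $d$ with probability at most $n^{-3}$. The total failure probability is at most $\sum_{s\ge1}n^sn^{-3s}=o(1)$.

Now suppose that $d<100\log n$. Put $\varrho_+=A\log n/n$ for a large absolute constant $A$, so that whp $G(n,\tau)\subset\Gamma(\varrho_+)$. Define $\varrho_-<\varrho_+$ by
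$$\mathbb P\big(\mathrm{Bin}(n-1,\varrho_-)<d\big)=n^{-0.95}.$$

Take a fixed set $S$ of $\lceil n^{0.96}\rceil$ vertices. By independence, whp some vertex of $S$ has fewer than $d$ neighbors outside $S$ in $\Gamma(\varrho_-)$. The first such vertex whp has no neighbor inside $S$. So whp $\Gamma(\varrho_-)$ has minimum degree less than $d$, and is contained in $G(n,\tau)$.

For $s\le n/(40A)$ we have
$$\mathbb P\big(\mathrm{Bin}(n-s,\varrho_-)<d\big)\le n^{-0.95}(1-\varrho_-)^{-s}\le n^{-0.9}.$$
If a set violates the lemma, then so does each component of the graph it induces in $G(n,\tau)$. Such a component $W$ has at least two vertices, because the minimum degree is at least $d$. It is connected in $\Gamma(\varrho_+)$, and each of its vertices has fewer than $d$ neighbors outside $W$ in $\Gamma(\varrho_-)$.

These conditions involve disjoint sets of pairs. The expected number of such sets of size at most $n/(40A)$ is therefore at most
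$$\sum_{s\ge2}\binom ns s^{s-2}\varrho_+^{s-1}n^{-0.9s}\le n\sum_{s\ge2}\big(3An^{-0.9}\log n\big)^s=o(1).$$
So $\alpha=1/(40A)$ works in both cases. ∎

## References

1. L. Asimow and B. Roth, *The rigidity of graphs*, Trans. Amer. Math. Soc. 245 (1978).
2. D. I. Bernstein, S. Dewar, S. J. Gortler, A. Nixon, M. Sitharam and L. Theran, *Maximum likelihood thresholds via graph rigidity*, Ann. Appl. Probab. 34 (2024).
3. B. Bollobás, *The isoperimetric number of random regular graphs*, European J. Combin. 9 (1988).
4. G. Brito, I. Dumitriu and K. D. Harris, *Spectral gap in random bipartite biregular graphs and applications*, Combin. Probab. Comput. 31 (2022).
5. A. Z. Broder, A. M. Frieze, S. Suen and E. Upfal, *Optimal construction of edge-disjoint paths in random graphs*, SIAM J. Comput. 28 (1998).
6. E. Gross and S. Sullivant, *The maximum likelihood threshold of a graph*, Bernoulli 24 (2018).
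7. S. L. Hakimi, *On the degrees of the vertices of a directed graph*, J. Franklin Inst. 279 (1965).
8. J. Huang, *Invertibility of adjacency matrices for random $d$-regular graphs*, Duke Math. J. 170 (2021).
9. B. Jackson, B. Servatius and H. Servatius, *The 2-dimensional rigidity of certain families of graphs*, J. Graph Theory 54 (2007).
10. S. Janson, *Random regular graphs: asymptotic distributions and contiguity*, Combin. Probab. Comput. 4 (1995).
11. F. J. Király, L. Theran and R. Tomioka, *The algebraic combinatorial approach for low-rank matrix completion*, J. Mach. Learn. Res. 16 (2015).
12. M. Krivelevich, A. Lew and P. Michaeli, *Rigid partitions: from high connectivity to random graphs*, J. Combin. Theory Ser. B (2025).
13. M. Krivelevich, A. Lew and P. Michaeli, *Combinatorial sufficient conditions for graph rigidity and applications to random graphs*, preprint (2026).
14. A. Lew, E. Nevo, Y. Peled and O. E. Raz, *Sharp threshold for rigidity of random graphs*, Bull. Lond. Math. Soc. 55 (2023).
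15. A. Mészáros, *The distribution of sandpile groups of random regular graphs*, Trans. Amer. Math. Soc. 373 (2020).
16. M. Molloy, H. Robalewska, R. W. Robinson and N. C. Wormald, *1-factorizations of random regular graphs*, Random Structures Algorithms 10 (1997).
17. Y. Peled, *On the $d$-rigidity phase transition in random graphs*, preprint (2026).
18. Y. Peled and N. Peleg, *On the rigidity of random graphs in high-dimensional spaces*, preprint (2024).
19. S. Tanigawa, *Sufficient conditions for the global rigidity of graphs*, J. Combin. Theory Ser. B 113 (2015).
20. K. Tikhomirov and P. Youssef, *The spectral gap of dense random regular graphs*, Ann. Probab. 47 (2019).
21. W. Whiteley, *Cones, infinity and 1-story buildings*, Structural Topology 8 (1983).
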